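\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\fS{\mathfrak S}
\def\tr{\operatorname{tr}}
\def\ad{\operatorname{ad}}
\def\wt{\operatorname{wt}}

\begin{document}

\begin{center}
{\bf\LARGE The Casson and Ohtsuki invariants\\[3pt] of a random homology sphere}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Fix a Heegaard surface $\Sigma$ of genus $g\ge 3$ in $S^3$. Cutting along $\Sigma$ and regluing by an element $\phi$ of the Torelli group $T_g$ produces an integral homology sphere $M_\phi$. The group $T_g$ is finitely generated \cite{johnson:1}. Call a probability measure $\mu$ on a group {\it admissible\/} if it is symmetric and its support is a finite generating set containing the identity. Choose such a measure on $T_g$, and let $w_n$ be the product of $n$ independent elements with law $\mu$. The manifold $M_n=M_{w_n}$ is a {\it random homology sphere}.

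Dunfield \cite[Meta Problem~1]{dunfield} has posed the general problem of finding how the standard invariants are distributed on random 3-manifolds. For homology spheres the first invariant to consider is the Casson invariant $\lambda$. Lubotzky, Maher and Wu \cite{lmw} found its distribution for walks confined to the Johnson kernel, a subgroup of infinite index in $T_g$. There $\lambda$ is a homomorphism, and it is asymptotically Gaussian at the scale $\sqrt n$. On $T_g$ itself it is not a homomorphism, and Broaddus, Farb and Putman \cite{bfp} showed that its maximum on the ball of radius $n$ has order $n^2$. Its typical size lies between the two.
\medskip

\noindent{\bf Theorem A.} {\sl There is a continuous, everywhere positive probability density $f$ on $\R$ such that
$$
\sup_{y\in\Z}\,\bigl|\,n\,\P(\lambda(M_n)=y)-f(y/n)\bigr|\longrightarrow 0 .
$$
It is the density of the Stratonovich integral $2\int_0^1A\circ dB$, where $(A,B)$ is a Brownian motion in $\R^r\oplus\R^r$, $r=\binom g3$, whose covariance is determined by $\mu$.}
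\medskip

The Fourier transform of $f$ is computed in (\ref{fourier}).

The Casson invariant is the first of the finite type invariants. The rational ones are the polynomials in the components $z_k$ of the logarithm of the Le--Murakami--Ohtsuki (LMO) invariant \cite{lmo,le}. Here $z_k$ takes values in the space $\A_k^c$ of connected trivalent diagrams with $2k$ vertices. Applying the $\mathfrak{so}_3$ weight system to $z_k$ gives a rational number $\omega_k$. Up to a nonzero factor, this is the coefficient of $(\log q)^k$ in the logarithm of the Ohtsuki series \cite{ohtsuki}. We also find the joint distribution of these invariants.
\medskip

\noindent{\bf Theorem B.} {\sl Let $d\ge1$, and suppose that either
\begin{enumerate}
\item[(i)] $g\ge3$, $F=(\omega_1,\dots,\omega_d)$ and $D=d(d+1)/2$, or
\item[(ii)] $g\ge d+2$, $F=(z_1,\dots,z_d)$ and $D=\sum_{k\le d}k\dim\A_k^c$.
\end{enumerate}
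Then the values of $F$ on the manifolds $M_\phi$ lie in a lattice $\Lambda$, and
$$
n^D\,\P(F(M_n)=y)=\fS(y)\,f(y_1/n,\dots,y_d/n^d)+o(1)
$$
uniformly in $y\in\Lambda$. Here $f$ is a continuous, everywhere positive probability density. The function $\fS\ge0$ is periodic, and it is positive exactly at the values taken by $F$.}
\medskip

In particular, in every genus $g\ge 3$, the probability that $M_n$ and $S^3$ have the same first $d$ Ohtsuki invariants is asymptotic to a positive multiple of $n^{-d(d+1)/2}$. The limit laws are those of iterated Brownian integrals contracted along trivalent graphs. Convergence in law holds for the whole LMO invariant in every genus $g\ge3$; see (\ref{lmo-weak}). Both this and Theorem~B are proved with $S^3$ replaced by any rational homology sphere.

All of these invariants are polynomial functions on the Malcev completion of $T_g$. We prove a local limit theorem for any family of such functions that can be included in a system of coordinates. This rests on the Gaussian estimates of Hebisch and Saloff-Coste \cite{hsc}, and is close to the local limit theorems on nilpotent groups of Alexopoulos \cite{alexopoulos} and Diaconis--Hough \cite{dh}. Theorem~A then follows quickly from a formula of Morita \cite{morita}.

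For Theorem~B one needs, for each $k$, commutators of length $2k$ in $T_g$ which change the invariants of degree $k$. When $k=1$ the relevant line in the lower central series of $T_g$ is known from the work of Morita and of Hain \cite{hain}, who detects it with a Heisenberg group. For the $\omega_k$ we find such commutators in every degree using only three handles. The tool is Cayley's identity for the derivatives of a determinant.

Related results are those of Dunfield and Wong \cite{dw} on quantum invariants at a fixed root of unity, and those of Even-Zohar, Hass, Linial and Nowik \cite{ehln} on finite type invariants of random knots. The former concern the model of Dunfield and Thurston \cite{dt}, in which the walk is on the full mapping class group. We do not treat that model here.
\medskip

\noindent{\bf Conventions:} The lower central series of a group $\pi$ is written $\pi=\pi^1\supseteq\pi^2\supseteq\cdots$. Functions on $\pi$ are extended linearly to $\Q\pi$. The symbol $\circ$ indicates Stratonovich integration. The letter $C$ stands for positive constants which do not depend on $n$.

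\section{Polynomial functions on groups}\label{polynomial}

Let $\pi$ be a finitely generated group and $J$ the augmentation ideal of $\Q\pi$. A function $F:\pi\to\Q$ has {\it degree $\le l$} if it vanishes on $J^{l+1}$. Since $J/J^2\cong H_1(\pi;\Q)$, such a function has a {\it symbol}
$$
\sigma_F:H_1(\pi;\Q)^{\otimes l}\to\Q,\qquad
\sigma_F(\phi_1\otimes\dots\otimes\phi_l)=F\bigl((\phi_1-1)\cdots(\phi_l-1)\bigr).
$$
The {\it Lie elements\/} of $H_1(\pi;\Q)^{\otimes l}$ are the linear combinations of iterated brackets of length $l$. By induction, the identity
$$
\phi\psi\phi^{-1}\psi^{-1}-1=\bigl((\phi-1)(\psi-1)-(\psi-1)(\phi-1)\bigr)\phi^{-1}\psi^{-1}
$$
gives the following.

\begin{lemma}\label{commutator}
If $\psi\in\pi^l$, then $\psi-1\in J^l$. If $\psi$ is an iterated commutator of $\phi_1,\dots,\phi_l$ and $F$ has degree $\le l$, then $F(\psi)-F(1)$ is the value of $\sigma_F$ on the corresponding iterated bracket. \qed
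\end{lemma}

\begin{definition}
Let $F=(F_1,\dots,F_m)$, where $F_i$ has degree $\le l_i$ and $l_i\ge1$. We call $l_i$ the {\it weight\/} of $F_i$. The family is {\it independent\/} if, for each $l$, the symbols of the $F_i$ of weight $l$ are linearly independent on the Lie elements of $H_1(\pi;\Q)^{\otimes l}$.
\end{definition}

Fix such a family and put $c=\max l_i$. Let $\sqrt{\pi^l}$ be the subgroup of elements having a positive power in $\pi^l$. The group $N=\pi/\sqrt{\pi^{c+1}}$ is torsion free and nilpotent. For $l=1,\dots,c$ in turn, choose elements of $\sqrt{\pi^l}$ which project to a basis of $\sqrt{\pi^l}/\sqrt{\pi^{l+1}}$, and give them weight $l$. Call all these elements $e_1,\dots,e_h$ and their weights $\nu_1\le\dots\le\nu_h$. Each element of $N$ is uniquely of the form $e_1^{t_1}\cdots e_h^{t_h}$. We use this to identify $N$ with $\Z^h$.

On this or any other space with weighted coordinates, set
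$$
\delta_\rho(t)=(\rho^{\nu_i}t_i)_i,\qquad \|t\|=\max_i|t_i|^{1/\nu_i}.
$$
We need two classical facts \cite{hall,bass,guivarch}:
\begin{enumerate}
\item[(a)] The $i$th coordinate of $t^{-1}t'$ is a polynomial in $(t,t')$ of weighted degree $\le\nu_i$.
\item[(b)] Word length on $N$ satisfies $C^{-1}\|t\|\le|t|\le C\|t\|$. In particular, $N$ has polynomial growth of degree $Q=\sum\nu_i$.
\end{enumerate}
Call a polynomial map between weighted spaces {\it filtered\/} if each component has weighted degree at most its own weight.

\begin{proposition}\label{coordinates}
An independent family $F$ factors through $N$ and is polynomial in $t$. There is a subfamily $x$ of $h-m$ of the coordinates $t_i$ such that $\Phi=(x,F)$ is a polynomial automorphism of $\R^h$ defined over $\Q$. The source and target have the same weights, and $\Phi$ and $\Phi^{-1}$ are filtered. Moreover, there are positive integers $a,b$ such that $\Phi(N)$ is contained in $a^{-1}\Z^h$ and is invariant under translation by $b\Z^h$.
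\end{proposition}

\begin{proof}
Suppose that $\phi^j\in\pi^l$, where $j\ge1$. Then $(\phi-1)(1+\phi+\dots+\phi^{j-1})\in J^l$. The second factor is a unit modulo $J^l$, so $\phi-1\in J^l$. This shows that $F$ factors through $N$ and that $e_i-1\in J^{\nu_i}$. Modulo $J^{c+1}$ we have
$$
e_1^{t_1}\cdots e_h^{t_h}=\sum_{j_1,\dots,j_h\ge0}\binom{t_1}{j_1}\cdots\binom{t_h}{j_h}(e_1-1)^{j_1}\cdots(e_h-1)^{j_h}.
$$
Hence $F_i$ is a polynomial of weighted degree $\le l_i$. It is therefore the sum of a linear form in the coordinates of weight $l_i$ and a polynomial in those of lower weight.

On an element $\psi$ of $\pi^{l_i}$ the coordinates of lower weight vanish, so the linear form takes the value $F_i(\psi)-F_i(1)$. By (\ref{commutator}), the linear forms of each weight are linearly independent. Complete them to a basis using some of the $t_i$, and let $x$ consist of the coordinates so chosen. Then $\Phi$ is block triangular with invertible linear diagonal blocks. Solving for $t$ one weight at a time gives a filtered inverse over $\Q$.

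Let $a$ be a common denominator of the coefficients of $\Phi$. If $b$ is sufficiently divisible, then $\Phi^{-1}(v+bv')-\Phi^{-1}(v)\in\Z^h$ for all $v\in a^{-1}\Z^h$ and $v'\in\Z^h$. This gives the last assertion.
\end{proof}

\section{Limit theorems for polynomial functions}\label{limit}

Throughout this section $\mu$ is an admissible measure on $\pi$ and $w_n$ is the associated walk. Let $\beta$ be the Brownian motion in $H_1(\pi;\R)$ whose covariance at time 1 is that of the class of $w_1$. Put
$$
\beta^{(l)}=\int_{0<s_1<\dots<s_l<1}\circ d\beta_{s_1}\otimes\dots\otimes\circ d\beta_{s_l}.
$$

\begin{proposition}\label{weak}
If $F$ has degree $\le l$, then $n^{-l/2}F(w_n)$ converges in law to $\sigma_F(\beta^{(l)})$. The convergence holds jointly for any finite family of such functions.
\end{proposition}

\begin{proof}
Let $c$ bound the degrees. Let $V$ be the real vector space with a basis $\epsilon_\phi$ indexed by the support of $\mu$. Define an algebra homomorphism $\iota$ from the tensor algebra of $V$, truncated above degree $c$, to $(\Q\pi/J^{c+1})\otimes\R$ by $\iota(\epsilon_\phi)=\log\phi$.

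As $\mu$ is symmetric, the $j$th step of the walk may be written $\phi_j^{\pm1}$, where $\phi_j$ has law $\mu$ and the sign is fair and independent. The vectors $\xi_j=\pm\epsilon_{\phi_j}$ are independent, identically distributed, bounded and centered, and
$$
w_n=\iota(\exp\xi_1\cdots\exp\xi_n).
$$
By Donsker's theorem in free nilpotent groups \cite{bfh}, the degree $j$ components of $\exp\xi_1\cdots\exp\xi_n$, divided by $n^{j/2}$, converge jointly in law. Their limits are the iterated Stratonovich integrals of the Brownian motion in $V$ with the covariance of $\xi_1$.

The functional $F\circ\iota$ kills tensors of degree $>l$. In degree $l$ it is the pullback of $\sigma_F$ along $V\to H_1(\pi;\R)$. The components of degree $<l$ tend to zero in probability after division by $n^{l/2}$.
\end{proof}

Now let $F$ be an independent family, and keep the notation of Section~\ref{polynomial}. Write $\mu_n$ for the law of the image of $w_n$ in $N$. Hebisch and Saloff-Coste \cite[Theorem~5.1]{hsc} prove the following estimates for any admissible measure on a group of polynomial growth of degree $Q$:
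\begin{align}
\mu_n(t)&\le Cn^{-Q/2}e^{-|t|^2/Cn},\label{upper}\\
|\mu_n(ts)-\mu_n(t)|&\le Cn^{-(Q+1)/2}e^{-|t|^2/Cn}&&\text{if }|s|\le1,\label{gradient}\\
\mu_n(t)&\ge C^{-1}n^{-Q/2}e^{-C|t|^2/n}&&\text{if }|t|\le n/C.\label{lower}
\end{align}
Put $D=\frac12\sum l_i$ and $\Delta_n=\delta_{1/\sqrt n}$.

\begin{theorem}\label{local}
The limit law of $\Delta_nF(w_n)$ has a continuous, everywhere positive density $f$. There is a function $\fS\ge0$ on $\Lambda=a^{-1}\Z^m$, periodic modulo $b\Z^m$, such that
$$
\sup_{y\in\Lambda}\,\bigl|\,n^D\,\P(F(w_n)=y)-\fS(y)f(\Delta_ny)\bigr|\longrightarrow0 .
$$
The support of $\fS$ is $F(\pi)$, and $\sum_{y\in\Lambda/b\Z^m}\fS(y)=b^m$.
\end{theorem}

\begin{proof}
The sets $G_n=\Delta_n\Phi(N)$ become dense in $\R^h$, because $\Phi(N)$ is periodic. Define a function $p_n$ on $G_n$ by
$$
p_n(\Delta_n\Phi(t))=n^{Q/2}\mu_n(t).
$$
Since $\Phi$ and $\Phi^{-1}$ are filtered, $1+\|\Phi(t)\|$ and $1+\|t\|$ are comparable. By (b) and (\ref{upper}),
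\begin{equation}\label{dominate}
p_n(u)\le Ce^{-\|u\|^2/C}.
\end{equation}
By (\ref{lower}), on each bounded set the $p_n$ have a common positive lower bound for large $n$.

Suppose that $u_n,u_n'\in G_n$ converge to the same point, and let $t_n,t_n'$ be the corresponding elements of $N$. The maps $\Delta_n\Phi^{-1}\Delta_n^{-1}$ converge locally uniformly to the top weight part of $\Phi^{-1}$. So $\Delta_nt_n$ and $\Delta_nt'_n$ have a common limit. The polynomials in (a) vanish on the diagonal, and hence so do their top weight parts. It follows that $\Delta_n(t_n^{-1}t_n')\to0$. By (b), $|t_n^{-1}t_n'|=o(\sqrt n)$, and (\ref{gradient}) then gives $p_n(u_n)-p_n(u_n')\to0$.

The Arzel\`a--Ascoli argument now applies. Every subsequence has a further subsequence, and a continuous function $p>0$ on $\R^h$, such that $p_n(u_n)\to p(u)$ whenever $u_n\in G_n$ and $u_n\to u$. The function $p$ also satisfies (\ref{dominate}). For the moment we work along such a subsequence.

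For $y\in\Lambda$ let $E_y=\{x:(x,y)\in\Phi(N)\}$. This is a finite union of cosets of $b\Z^{h-m}$, and it depends only on $y$ modulo $b\Z^m$. Let $e(y)$ be its number of points per unit volume, so that $e(y)>0$ exactly when $y\in F(\pi)$. Set
$$
\bar e=b^{-m}\sum_{y\in\Lambda/b\Z^m}e(y),\qquad \fS(y)=e(y)/\bar e,\qquad f(\eta)=\bar e\int p(x,\eta)\,dx .
$$
The function $f$ is continuous and positive, and it vanishes at infinity. We have
\begin{equation}\label{fiber}
n^D\,\P(F(w_n)=y)=n^{D-Q/2}\sum_{x\in E_y}p_n(\Delta_nx,\Delta_ny).
\end{equation}
The factor $n^{D-Q/2}$ is the determinant of $\Delta_n$ on the $x$ coordinates, so the right side is a Riemann sum.

To prove uniform convergence it is enough to consider sequences $y_n$ which are constant modulo $b\Z^m$, and for which $\Delta_ny_n$ either converges or tends to infinity. If $\Delta_ny_n\to\eta$, then (\ref{fiber}) tends to $\fS(y_n)f(\eta)$ by (\ref{dominate}) and dominated convergence. If $\Delta_ny_n\to\infty$, then (\ref{fiber}) and $f(\Delta_ny_n)$ both tend to zero by (\ref{dominate}). This proves the asserted limit along our subsequence.

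Summing it against a continuous function $\chi$ of compact support gives
$$
\E\,\chi(\Delta_nF(w_n))\longrightarrow\int\chi f .
$$
Thus $f$ is a density for the limit law in (\ref{weak}). Being continuous, it does not depend on the subsequence. The full sequence therefore converges.
\end{proof}

\begin{lemma}\label{shift}
If $\psi\in\pi$ satisfies $F(\phi\psi)=F(\phi)+y_0$ for all $\phi$, then $\fS(y+y_0)=\fS(y)$ for all $y$.
\end{lemma}

\begin{proof}
We have
$$
\P(F(w_n)=y+y_0)-\P(F(w_n)=y)=\sum_{F(t)=y}\bigl(\mu_n(t\psi)-\mu_n(t)\bigr).
$$
Summing (\ref{gradient}) over the fiber, as in (\ref{fiber}), shows that this is $O(n^{-D-1/2})$. Now apply (\ref{local}) and use $f(0)>0$.
\end{proof}

\section{The LMO invariant on the Torelli group}\label{lmo}

Here we recall the topological results that make Section~\ref{limit} applicable. Let $M=V_-\cup_\Sigma V_+$ be a genus $g$ Heegaard splitting of an oriented rational homology sphere. For $\phi\in T_g$, form $M_\phi$ by identifying $x\in\partial V_+$ with $\phi(x)\in\partial V_-$. It has the same homology as $M$. We regard invariants of rational homology spheres as functions of $\phi$.

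Put $H=H_1(\Sigma;\Q)$, and let $L_\pm$ be the kernel of $H\to H_1(V_\pm;\Q)$. These are complementary Lagrangian subspaces. Let $\ell(x,y)$ be the linking number of $x$ with a copy of $y$ pushed into $V_+$. It vanishes if $x\in L_-$ or $y\in L_+$, and $\ell(x,y)-\ell(y,x)$ is the intersection number up to sign. So there are bases $p_i$ of $L_+$ and $q_i$ of $L_-$ with
\begin{equation}\label{bases}
\ell(p_i,q_j)=\delta_{ij},\qquad \ell(q_i,\,\cdot\,)=\ell(\,\cdot\,,p_i)=0 .
\end{equation}

Let $\Sigma^\circ$ be the complement of an open disk in $\Sigma$. Its Torelli group $T_{g,1}$ surjects onto $T_g$. The Johnson homomorphism $\tau:T_{g,1}\to\Lambda^3H_1(\Sigma;\Z)$ is surjective, and it induces an isomorphism
$$
H_1(T_g;\Q)\cong\Lambda^3H\Big/\Bigl(H\wedge\sum p_i\wedge q_i\Bigr)
$$
\cite{johnson:survey,johnson:3}. The components of $\tau$ in $\Lambda^3L_+$ and $\Lambda^3L_-$ are thus well defined on $T_g$.

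Let $\A_k$ be the rational vector space spanned by trivalent graphs with $2k$ vertices and a cyclic order at each vertex, modulo the antisymmetry and IHX relations. It is the direct sum of $\A_k^c$ and the span of the disconnected graphs. Let $Z=1+\sum Z_k$ be the LMO invariant \cite{lmo}, normalized to be multiplicative under connected sum. Its logarithm is $\sum z_k$, where $z_k$ is the component of $Z_k$ in $\A_k^c$.

For $u_1,\dots,u_{2k}\in\Lambda^3H$ we define the {\it contraction\/} $\langle u_1,\dots,u_{2k}\rangle\in\A_k$. It is multilinear, so suppose that each $u_i$ is a product of three vectors. Draw $u_i$ as a vertex with three cyclically ordered legs labeled by these vectors. Sum the graphs obtained by matching all the legs in pairs, never pairing two legs at the same vertex. Each pair contributes a factor $\ell(x,y)$, where $x$ is the label at the earlier vertex and $y$ the label at the later one. Write $\langle\ \rangle^c$ for the component in $\A_k^c$.

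We use the splitting formula, proved by Lescop \cite{lescop} for the configuration space invariant and by Massuyeau \cite{massuyeau} for $Z$. Let $X_1,\dots,X_m$ be disjoint handlebodies in $M$. Let $X_i'$ be a handlebody with the same boundary as $X_i$, and suppose that $H_1(\partial X_i;\Q)$ has the same kernel in both. The triple cup product of $X_i\cup-X_i'$ is an element of $\Lambda^3H_1(X_i;\Q)$. For $I\subseteq\{1,\dots,m\}$, let $M_I$ be obtained by replacing $X_i$ with $X_i'$ for $i\in I$. The formula says that
$$
\sum_I(-1)^{m-|I|}Z_k(M_I)
$$
vanishes when $m>2k$. When $m=2k$ it is $\kappa_k$ times the contraction of the triple cup products by linking numbers in $M$. Here $\kappa_k$ is a nonzero rational constant that depends only on $k$ and on conventions.

\begin{proposition}\label{symbol}
The functions $Z_k$ and $z_k$ on $T_g$ have degree $\le2k$. Their symbols are $\kappa_k\langle\ \rangle$ and $\kappa_k\langle\ \rangle^c$. The two symbols agree on Lie elements.
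\end{proposition}

\begin{proof}
Let $\phi_1,\dots,\phi_m\in T_{g,1}$. Take the $X_i$ to be thickened parallel copies of $\Sigma^\circ$, ordered from $V_-$ to $V_+$, and take $X_i'$ to be the mapping cylinder of $\phi_i$. The kernels agree because $\phi_i$ acts trivially on $H$. By Johnson's description of $\tau$ in terms of mapping tori \cite{johnson:survey}, the triple cup product is $\tau(\phi_i)$, up to a fixed sign. The linking pairing between $X_i$ and $X_j$ is $\ell$ when $i<j$. The manifold $M_I$ is obtained by regluing with the ordered product of the $\phi_i$, $i\in I$. So the alternating sum above is $Z_k((\phi_1-1)\cdots(\phi_m-1))$. This proves the assertions about $Z_k$, and those about $z_k$ follow by projection.

The difference $Z_k-z_k$ is a polynomial in $Z_1,\dots,Z_{k-1}$. These functions are constant on the $2k$th term of the lower central series. The last assertion now follows from (\ref{commutator}).
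\end{proof}

Together with (\ref{weak}), this gives the limit law of the LMO invariant.

\begin{corollary}\label{lmo-weak}
For all $g\ge3$ and all admissible $\mu$, the variables $n^{-k}z_k(M_n)$, $k\ge1$, converge jointly in law to
$$
\kappa_k\int_{0<s_1<\dots<s_{2k}<1}\langle\circ d\beta_{s_1},\dots,\circ d\beta_{s_{2k}}\rangle^c .
$$
\end{corollary}

\section{The Casson invariant}\label{casson}

In this section $M=S^3$ and $r=\binom g3$. In suitable integral bases, the components of $\tau$ in $\Lambda^3L_+$ and $\Lambda^3L_-$ form a surjective homomorphism $(\tau_+,\tau_-):T_g\to\Z^r\oplus\Z^r$, and Morita's formula \cite{morita} reads
\begin{equation}\label{morita}
\lambda(\phi\psi)=\lambda(\phi)+\lambda(\psi)+2\,\tau_+(\phi)\cdot\tau_-(\psi).
\end{equation}
Let $A=\tau_+(\beta)$ and $B=\tau_-(\beta)$.

\begin{proof}[Proof of Theorem A]
By (\ref{morita}), $\lambda$ has degree $\le2$ and its symbol is $u\otimes v\mapsto2\tau_+(u)\cdot\tau_-(v)$. This form is not symmetric, so $\lambda$ by itself is an independent family. Thus (\ref{local}) applies with $D=1$, and (\ref{weak}) identifies the limit with $2\int_0^1A\circ dB$.

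It remains to find $\fS$. The Johnson kernel contains an element $\psi$ with $\lambda(\psi)=1$, coming from surgery on a trefoil \cite[Lemma~4]{lmw}. By (\ref{morita}) and (\ref{shift}), $\fS$ is constant on $\Z$. It vanishes off $\Z$, so the normalization in (\ref{local}) forces the constant to be 1.
\end{proof}

The limit law can be written in closed form. Regarding $A_1$ and $B_1$ as column vectors, put $P=\E A_1A_1^t$, $R=\E B_1B_1^t$ and $G=\E A_1B_1^t$.

\begin{proposition}\label{fourier}
Let $U(\eta)$ be the upper left $r\times r$ block of
$$
\exp\eta\begin{pmatrix}-G&-P\\ R&G^t\end{pmatrix}.
$$
Then $\int e^{i\xi y}f(y)\,dy=\det U(2i\xi)^{-1/2}$, where the square root is chosen by continuity. If $G=0$, this equals $\prod_j\cosh(2\xi\sqrt{\alpha_j})^{-1/2}$, where the $\alpha_j$ are the eigenvalues of $PR$.
\end{proposition}

\begin{proof}
We follow the classical method of Cameron and Martin. Let $\eta$ be real and small, and let $V(\eta)$ be the lower left block of the same exponential. For $0\le s\le1$ set $K(s)=\eta V(s\eta)U(s\eta)^{-1}$ and $c(s)=-\frac12\log\det U(s\eta)$. Both vanish at $s=0$, and
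$$
K'=KPK+\eta(KG+G^tK)+\eta^2R,\qquad c'=\tfrac12\tr(PK+\eta G).
$$
In particular $K$ is symmetric. By It\^o's formula, these equations say that
$$
\exp\Bigl(\tfrac12A_s^tK(1-s)A_s+c(1-s)+\eta\int_0^sA\circ dB\Bigr)
$$
is a local martingale. Both $\sup_s|A_s|^2$ and $\sup_s|\int_0^sA\circ dB|$ have a finite exponential moment, so for small $\eta$ it is a martingale. Comparing $s=0$ with $s=1$ gives
$$
\E\exp\Bigl(\eta\int_0^1A\circ dB\Bigr)=\det U(\eta)^{-1/2}.
$$
The left side is holomorphic in a strip around the imaginary axis, so the identity continues to $\eta=2i\xi$. When $G=0$, we have $U(\eta)=\cos(\eta\sqrt{PR})$.
\end{proof}

\begin{corollary}\label{recurrent}
Almost surely, every integer occurs infinitely often in the sequence $\lambda(M_n)$.
\end{corollary}

\begin{proof}
Fix $y\in\Z$, and use the coordinates $(x,\lambda)$ of (\ref{coordinates}). The function $\tau_-$ depends only on the coordinates of weight 1, which belong to $x$. So, for given $\phi$ and $x$, formula (\ref{morita}) shows that at most one $t\in N$ satisfies $\lambda(\phi t)=y$. Summing (\ref{upper}) over $x$ gives $\P(\lambda(\phi w_n)=y)\le C/n$, uniformly in $\phi$.

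The number of visits to $y$ up to time $n$ therefore has second moment $O(\log^2n)$. By Theorem~A, its mean is asymptotic to $f(0)\log n$. The Kochen--Stone lemma \cite{ks} shows that there are infinitely many visits with positive probability. As a function of the starting point of the walk, this probability is bounded and harmonic on the nilpotent group $N$, and so is constant \cite{dm}. By L\'evy's zero-one law it equals 1.
\end{proof}

\section{Invariants of higher degree}\label{higher}

We return to an arbitrary rational homology sphere $M$. The $\mathfrak{so}_3$ weight system $\wt:\A_k\to\Q$ places the alternating tensor $\epsilon_{abc}$, $a,b,c\in\{1,2,3\}$, at each vertex and contracts indices along the edges. By definition, $\omega_k=\wt(z_k)$.

\begin{theorem}\label{main}
Theorem~B holds for every admissible measure on $T_g$ and every genus $g$ Heegaard splitting of a rational homology sphere.
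\end{theorem}

By (\ref{symbol}), $\omega_k$ and the coordinates of $z_k$ in a basis of $\A_k^c$ have degree $\le 2k$. Give them weight $2k$. Then $\Delta_n$ divides them by $n^k$, and the number $D$ of Section~\ref{limit} is the one in Theorem~B. In view of (\ref{local}), we have only to show that the two families are independent. By (\ref{symbol}), this is the content of the next two statements.

\begin{proposition}\label{key}
If $g\ge3$ and $k\ge1$, there is a Lie element $\zeta$ of $(\Lambda^3H)^{\otimes2k}$ with $\wt\langle\zeta\rangle\ne0$.
\end{proposition}

\begin{proposition}\label{graphs}
If $g\ge k+2$, the contractions of the Lie elements of $(\Lambda^3H)^{\otimes2k}$ span $\A_k^c$.
\end{proposition}

They are proved in Section~\ref{proofs}. Before turning to them we record two consequences of (\ref{main}).

\begin{corollary}
Let $F$ be as in Theorem~B. If $d\ge2$, then almost surely $F(M_n)$ takes each value only finitely often. If $M=S^3$ and $y\in F(T_g)$, then, conditioned on $F(M_n)=y$, the manifold $M_n$ is hyperbolic of Heegaard genus exactly $g$ with probability tending to~1.
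\end{corollary}

\begin{proof}
When $d\ge2$ we have $D\ge3$, and the first assertion follows from the Borel--Cantelli lemma. By \cite[Theorem~2]{lmw}, the probability that $M_n$ is not hyperbolic of Heegaard genus $g$ decays exponentially. The event on which we condition has probability of order $n^{-D}$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofs}

To prove (\ref{key}) we express $\wt\langle\ \rangle$ in terms of differential operators. The passage from contractions of diagrams to a Weyl algebra by means of a weight system appears in the work of Habiro and Massuyeau \cite{hm}.

Consider the polynomial ring over $\Q$ in variables $t_{ia}$, where $1\le i\le g$ and $1\le a\le3$. For $x\in H$ define operators $x^a$, depending linearly on $x$, by
$$
p_i^a=\partial/\partial t_{ia},\qquad q_i^a=\text{multiplication by }t_{ia}.
$$
Operators with different upper indices commute. Hence
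$$
\rho(x\wedge y\wedge w)=\sum_{a,b,c}\epsilon_{abc}\,x^ay^bw^c
$$
is a well defined linear function on $\Lambda^3H$. Extend $\rho$ to an algebra homomorphism on the tensor algebra of $\Lambda^3H$. For an operator $S$, let $\Omega(S)$ be the constant term of the polynomial $S(1)$.

\begin{lemma}\label{wick}
For all $\zeta\in(\Lambda^3H)^{\otimes2k}$ we have $\wt\langle\zeta\rangle=\Omega(\rho(\zeta))$.
\end{lemma}

\begin{proof}
By (\ref{bases}), $\Omega(x^ay^b)=\delta_{ab}\,\ell(x,y)$. Wick's formula, obtained by moving the derivatives to the right, evaluates $\Omega$ on any product of the operators $x^a$. The result is a sum over all matchings of the factors in pairs. Each pair contributes the value of $\Omega$ on its two factors, taken in their original order.

Apply this to $\rho(u_1)\cdots\rho(u_{2k})$ with each $u_i$ decomposable. Two factors from the same $\rho(u_i)$ have different upper indices, so matchings that pair them contribute zero. Any other matching contributes its product of linking numbers, multiplied by the contraction of the tensors $\epsilon_{abc}$ along the resulting graph. The sum is $\wt\langle u_1,\dots,u_{2k}\rangle$.
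\end{proof}

\begin{proof}[Proof of (\ref{key})]
Put $u=p_1\wedge p_2\wedge p_3$ and $v=q_1\wedge q_2\wedge q_3$, and consider the Lie element
$$
\zeta=\bigl[\,u,\,(\ad[u,v])^{k-1}v\,\bigr]
$$
of length $2k$. The operator $X=\rho(v)$ is multiplication by $\theta=\det(t_{ia})_{i,a\le3}$, and $Y=\rho(u)$ is $\det(\partial/\partial t_{ia})_{i,a\le3}$. Cayley's identity (see \cite{css}) states that
$$
Y\theta^j=j(j+1)(j+2)\,\theta^{j-1}.
$$
So the commutator $E=[Y,X]$ satisfies
$$
E\theta^j=3(j+1)(j+2)\,\theta^j .
$$
Its eigenvalues on $1$ and $\theta$ are $6$ and $18$. It follows that $(\ad E)^{k-1}X$ takes $1$ to $12^{k-1}\theta$. Since $Y(1)=0$ and $Y\theta=6$, (\ref{wick}) gives
$$
\wt\langle\zeta\rangle=6\cdot12^{k-1}\ne0 .\qedhere
$$
\end{proof}

When the genus is allowed to be arbitrarily large, (\ref{graphs}) goes back to Garoufalidis--Levine \cite{gl} and Habiro \cite{habiro}. The following argument supplies an explicit genus, which we have not tried to optimize.

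\begin{proof}[Proof of (\ref{graphs})]
By (\ref{symbol}), these contractions lie in $\A_k^c$. Diagrams with a single leg vanish \cite{vogel}, so a graph with a separating edge is zero in $\A_k^c$. It is therefore enough to realize a connected trivalent graph $\Gamma$ with no separating edge.

Such a graph has no loops and no cut vertices. By \cite{lec}, its vertices can be numbered $1,\dots,2k$ so that each vertex but the first has an earlier neighbor and each but the last has a later one. For each $j$, the first $j$ vertices then span a connected subgraph, and so do the last $2k-j$. The number of edges joining the two sets is at most $3j-2(j-1)=j+2$. Likewise it is at most $2k-j+2$. So it is at most $k+2$.

Regard an edge joining the vertices $i<j$ as the open interval $(i,j)$. No point lies in more than $k+2$ of these intervals. Coloring them greedily from left to right, we can use the colors $1,\dots,k+2$ in such a way that intervals of the same color are disjoint. If an edge has color $c$, label its earlier end $p_c$ and its later end $q_c$. Let $u_j$ be the exterior product of the three labels at vertex $j$, in their cyclic order, and put
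$$
\zeta=[\dots[[u_1,u_2],u_3],\dots,u_{2k}].
$$

In the expansion of $\zeta$, every term other than $u_1\otimes\dots\otimes u_{2k}$ begins with some $u_j$ with $j\ge2$. This factor has a leg labeled by some $q_c$. As $\ell(q_c,\,\cdot\,)=0$, the contraction of such a term vanishes.

In $\langle u_1,\dots,u_{2k}\rangle$, a matching contributes only if it pairs each $q_c$ with a $p_c$ at a strictly earlier vertex. The intervals of color $c$ are disjoint, so the first $q_c$ must be paired with the first $p_c$, the second with the second, and so on. There is thus exactly one such matching, and it reassembles $\Gamma$. Hence $\langle\zeta\rangle=\Gamma$.
\end{proof}

This completes the proof of Theorem~\ref{main}, and with it that of Theorem~B.

\end{document}
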